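# A short proof of the uniqueness and universality of the Brownian map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Gall proved that, for $q=3$ and for every even $q\ge4$, uniform rooted $q$-angulations with $n$ faces converge to the Brownian map when distances are multiplied by $c_qn^{-1/4}$. We give a short proof of this theorem. Its main step is a count showing that, along a geodesic between two random vertices of a quadrangulation, the distance to a third random vertex rarely changes direction. The only substantial inputs are bijections with labeled maps and the convergence of labeled trees.

## 1. Introduction

This paper gives a short proof of Le Gall's theorem [LG13] on the scaling limit of random $q$-angulations. The case of quadrangulations was proved independently by Miermont [Mi13].

A planar map is a finite connected multigraph drawn on the sphere without crossings, up to orientation-preserving homeomorphism. It is rooted if one oriented edge is distinguished, and it is a $q$-angulation if every face has degree $q$. Let $q=3$, or let $q\ge4$ be even. Write $\mathbf m_n$ for the vertex set of a uniform rooted $q$-angulation with $n$ faces ($n$ is even if $q=3$), and $d$ for its graph distance.

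**Theorem 1.1.** *Let $c_3=6^{1/4}$, and let $c_q=(9/(q(q-2)))^{1/4}$ for even $q$. Then*
$$(\mathbf m_n,\,c_qn^{-1/4}d)\longrightarrow(\mathbf m_\infty,D^*)$$
*in distribution for the Gromov–Hausdorff topology. The limit is the Brownian map, and does not depend on $q$.*

We recall the definition of the limit. Let $\mathbf e$ be a normalized Brownian excursion. The pseudometric
$$d_{\mathbf e}(s,t)=\mathbf e_s+\mathbf e_t-2\min_{[s\wedge t,s\vee t]}\mathbf e$$
on $[0,1]$ defines the continuum random tree (CRT). Given $\mathbf e$, let $Z$ be the continuous centered Gaussian process with $Z_0=0$ and $E[(Z_s-Z_t)^2\mid\mathbf e]=d_{\mathbf e}(s,t)$. With the cyclic convention $[s,t]=[s,1]\cup[0,t]$ for $t<s$, set
$$D^\circ(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[t,s]}Z\Big).$$
Then $D^*$ is the largest pseudometric that is bounded by $D^\circ$ and vanishes wherever $d_{\mathbf e}$ does. Equivalently, it is the infimum of the sums of $D^\circ$ along finite sequences of points of the CRT. It is continuous, and $\mathbf m_\infty=[0,1]/\{D^*=0\}$. By [LG07, Theorem 3.4], this quotient can also be described through the zeros of $D^\circ$, as in [LG13]. Our proof does not use that fact.

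The two known proofs are long, and both rest on the study of subsequential limits in [LG07] and [LG10]. Le Gall's uses maps with geodesic boundaries and a multiscale analysis of the Brownian snake. Miermont's uses continuum limits of labeled maps with up to four faces. None of this is needed below.

Here is the argument. Any subsequential limit $D$ of the rescaled distances satisfies $D\le D^*$, and the difficulty is the reverse inequality. Take three uniform vertices $x_1,x_2,x_3$ in a quadrangulation with about $N^4$ faces. Let $F(t)$ be the distance from $x_3$ to the set of vertices lying at position $t$ on some geodesic from $x_1$ to $x_2$. Where $F$ is monotone, the geodesic heads straight toward or away from $x_3$, and there $D$ and $D^*$ agree.

Since distances are of order $N$, the function $F$ trivially has $O(N/k)$ monotone runs of length at least $k$. We improve this to $O((N/k)^{1-\beta})$. A local minimum of $F$ provides a vertex $z$ from which $x_1,x_2,x_3$ are reached in different directions. If the delays in Miermont's bijection are tuned at $z$, the labeled map consists of three random walks issued from $z$, with trees grafted on them. Counting these gives back the trivial bound, and the absence of a shortcut from $x_1$ to $x_2$ gives the extra power.

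The function $F$ and this choice of delays are, to our knowledge, new. Several other ideas are borrowed.

- The plan of covering a geodesic by pieces of geodesics to a third point, and of treating the remainder by a Hölder comparison (Proposition 5.2), is common to [LG13] and [Mi13]. It is also followed in [CMR25] for maps with large faces.
- Counting with several sources, and gaining a power from the absence of shortcuts, come from [Mi13]. The decomposition of three-face maps into chains is due to Bouttier and Guitter [BG08].
- Proposition 3.1 is a discrete form of a theorem of [Mi09], proved with the same choice of delays.
- Lemma 5.1 and Proposition 5.3 are versions of results of [LG10], for which we give short proofs. Trapping a geodesic by typical ones is an idea of Bettinelli [Be16].
- The passage from quadrangulations to general $q$ is Le Gall's re-rooting argument [LG13, Section 8.3].

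Section 2 states the known results that we use and constructs subsequential limits. Section 3 sets up the counting. Section 4 contains the main estimate, and Section 5 two comparisons between $D$ and $D^*$. Theorem 1.1 is proved in Section 6, and the constant $c_3$ is computed in Section 7. We write $A\lesssim B$ when $A$ is at most a constant times $B$.

## 2. Labeled maps and subsequential limits

### 2.1. The bijection with several sources

A *labeled map* is a planar map with integer labels on its vertices, which differ by at most $1$ along each edge. Let $Q$ be an unrooted quadrangulation with $n$ faces. Consider vertices $x_1,\dots,x_k$ (the *sources*) and integers $\tau_1,\dots,\tau_k$ (the *delays*) such that, for $i\ne j$,
$$|\tau_i-\tau_j|<d(x_i,x_j),\qquad \tau_i-\tau_j+d(x_i,x_j)\in2\mathbb Z.\tag{2.1}$$
Put $\ell(v)=\min_i(d(x_i,v)+\tau_i)$. Miermont's bijection [Mi09, Section 2] associates with these data a labeled map $M$ with $n$ edges and $k$ faces $f_1,\dots,f_k$. Its vertices are those of $Q$ other than the sources, and its labels are given by $\ell$.

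One recovers $Q$ and the sources from $M$ as follows. Place $x_i$ inside $f_i$; its label $\tau_i$ is one less than the smallest label on $f_i$. Join each corner of $f_i$ to its *successor*, which is the next corner with a smaller label along the contour of $f_i$, or $x_i$ if there is none. These are the edges of $Q$. For $k=1$ the map $M$ is a tree, and this is the Cori–Vauquelin–Schaeffer bijection. The letter $d$ always denotes the distance in $Q$.

Taking successors repeatedly from a corner of $f_i$ gives its *successor path*, which is a geodesic to $x_i$. In particular,
$$\ell(v)=d(x_i,v)+\tau_i\quad\text{if $v$ is incident to $f_i$.}\tag{2.2}$$
Suppose that two corners of a face, at vertices $u$ and $u'$, are the ends of an arc of its contour with smallest label $\mu$. Then their successor paths coincide from label $\mu-1$ downward, so that
$$d(u,u')\le\ell(u)+\ell(u')-2\mu+2.\tag{2.3}$$

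**Lemma 2.1.** *Suppose that $z\notin\{x_1,\dots,x_k\}$, and that no neighbor of $z$ is closer than $z$ to two of the $x_i$. Then the delays $\tau_i=-d(x_i,z)$ satisfy (2.1), $\ell(z)=0$, and $z$ is incident to every face of $M$.*

*Proof.* The parity condition holds because $Q$ is bipartite. If $|\tau_i-\tau_j|=d(x_i,x_j)$, one of $x_i,x_j$ lies on a geodesic from $z$ to the other, and the first step of this geodesic contradicts the assumption.

Now let $u$ be a neighbor of $z$ closer to $x_i$. Then $\ell(u)=-1$, so an edge from $z$ to $u$ joins a corner of $z$, in some face $f_j$, to its successor. Hence $u$ is closer to $x_j$, and $j=i$. ∎

### 2.2. Coding $q$-angulations by trees

Distinguish a uniform vertex $\partial$ in the random $q$-angulation. The bijection of [BDG04] codes the pointed map by a labeled tree. Following the contour of this tree gives vertices $v_0,\dots,v_\sigma$ of the map, integer heights $C_0,\dots,C_\sigma$ and labels $\Lambda_0,\dots,\Lambda_\sigma$. Each vertex $v\ne\partial$ has a first corner $i(v)$, with $v_{i(v)}=v$. We let $i(\partial)$ be an index minimizing $\Lambda$, and put $\theta(v)=i(v)/\sigma$. Sequences are interpolated linearly.

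**Theorem 2.2** ([BDG04], [MM07], [Mi06], [Mi08]). *The following properties hold, with $O(1)$ terms depending only on $q$.*

1. *We have $d(\partial,v_i)=\Lambda_i-\min\Lambda+O(1)$. For every cyclic interval $[i,j]$, we have $d(v_i,v_j)\le\Lambda_i+\Lambda_j-2\min_{[i,j]}\Lambda+O(1)$.*
2. *We have $|C_{i+1}-C_i|\le1$. If $i<j$ and $C_i=C_j=\min_{[i,j]}C$, then $d(v_i,v_j)=O(1)$.*
3. *For some $\lambda_q>0$, the process $(\lambda_qn^{-1/2}C_{\sigma t},\,c_qn^{-1/4}\Lambda_{\sigma t})_{0\le t\le1}$ converges in distribution to $(\mathbf e,Z)$.*
4. *The empirical measure of the times $\theta(v)$ converges in probability to Lebesgue measure.*

The first two properties are features of the bijection; in the second, $v_i$ and $v_j$ lie on a common face. For even $q$, the third is [MM07, Theorem 8], stated in contour form in [Ma18, Theorem 2]. The fourth then holds because $j$ steps of the contour visit $(1-2/q)j+O(\max C)$ vertices. Triangulations are discussed in Section 7. For $q=4$ we use the tree of Section 2.1 with the single source $\partial$, and $\sigma=2n$.

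We also use three standard almost sure facts. The local minima of $\mathbf e$ are distinct. The process $Z$ is Hölder continuous with every exponent less than $1/4$. Finally, $Z$ is a function on the CRT, and is not monotone along any nontrivial segment. Indeed, such a segment overlaps the ancestral line of a rational time, along which $Z$ is a Brownian motion.

### 2.3. Subsequential limits

Set $D_n(i/\sigma,j/\sigma)=c_qn^{-1/4}d(v_i,v_j)$, and interpolate bilinearly. Let $y_1,y_2,\dots$ be independent uniform vertices. Let $U_1,U_2,\dots$ be independent uniform variables on $[0,1]$, independent of all limiting processes.

**Proposition 2.3.** *Every sequence of values of $n$ tending to infinity has a subsequence along which, jointly with Theorem 2.2(3), $D_n$ converges in distribution to a continuous pseudometric $D$, and $(\theta(y_j))_j$ converges to $(U_j)_j$. Moreover,*
$$D\le D^*\qquad\text{and}\qquad D(U_1,U_2)\overset{(d)}=Z_{U_1}-\min Z.\tag{2.4}$$
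*The same holds if $n$ is random and tends to infinity.*

*Proof.* This is the standard argument of [LG07, Section 3]. By property 1 and the triangle inequality, the modulus of continuity of $D_n$ is controlled by that of the rescaled labels. This gives tightness, and $D\le D^\circ$ for any limit. The convergence of the $\theta(y_j)$ follows from property 4. Since $d(y_1,y_2)$ has the law of $d(y_1,\partial)$, we obtain the identity in (2.4).

To get $D\le D^*$, it remains to see that $d_{\mathbf e}(s,t)=0$ implies $D(s,t)=0$. As local minima are distinct, we may assume that $s<t$ and that $\mathbf e>\mathbf e_s=\mathbf e_t$ on $(s,t)$. Use Skorokhod's representation, and take $s<s'<t'<t$. For large $n$, the excursion interval $[i,j]$ of $C$ above the level $\lfloor\min_{[\sigma s',\sigma t']}C\rfloor-1$ that contains $[\sigma s',\sigma t']$ lies inside $[\sigma s,\sigma t]$. By property 2, $D$ therefore vanishes somewhere on $[s,s']\times[t',t]$. Let $s'\to s$ and $t'\to t$. ∎

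## 3. Chains and uniqueness of geodesics

It will be enough to identify $D$ along one sequence of quadrangulations, and we are free to randomize their size. Until Theorem 6.1, we take $q=4$ and choose $n$ uniformly in $[N^4,2N^4)$, where $N$ is a large integer. We write $Q_N$ for the resulting quadrangulation.

### 3.1. Weights

Give the weight $12^{-n}$ to a quadrangulation with $n$ faces, and to a labeled map with $n$ edges. Suppose that a rule attaches a finite set of *marks* to each unrooted quadrangulation with $k$ distinguished vertices. Let $W$ be the total weight of the objects carrying one mark. There are of order $12^nn^{-5/2}$ rooted quadrangulations with $n$ faces, each with $n+2$ vertices, and an unrooted object has at most $4n$ rootings. Thus, for $Q_N$ with $k$ independent uniform vertices,
$$E[\text{number of marks}]\lesssim N^{-4}(N^4)^{7/2-k}\,W=N^{10-4k}\,W.\tag{3.1}$$

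Rooted labeled plane trees with a given root label have total weight $\sum_n3^n\mathrm{Cat}_n12^{-n}=2$. Normalizing gives the *random tree*. It is a Galton–Watson tree with geometric($1/2$) offspring distribution and independent uniform label increments in $\{-1,0,1\}$. If its root label is $x\ge0$, it contains a label $\le0$ with probability [BDG03]
$$w(x)=\frac2{(x+1)(x+2)}.$$
Writing $\bar g(x)=\frac13(g(x-1)+g(x)+g(x+1))$, one checks that $\bar w-w=w\bar w$ for $x\ge1$.

A *chain* of length $s\ge0$ is a path with labels $X_0=0,X_1,\dots,X_s$, with a labeled tree grafted on each side of each of its vertices. In the *infinite random chain*, $X$ is a random walk with uniform steps in $\{-1,0,1\}$, and the trees are independent random trees given $X$. Since $12^{-s}2^{2s+2}=4\cdot3^{-s}$, the weight of a set of chains is $4$ times the expected number of $s$ for which the first $s$ steps of the infinite random chain belong to that set.

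Let $T_j$ be the hitting time of $-j$ by $X$. When $T_{j+1}<\infty$, define $\xi_j\ge0$ by requiring that the smallest label in the trees grafted at times in $[T_j,T_{j+1})$ be $-j-\xi_j$. In the infinite random chain, the $\xi_j$ are independent and identically distributed, and
$$E\,\#\{s<T_1:X_s=y\}=3\qquad\text{for every }y\ge0.\tag{3.2}$$
A union bound over the trees then gives, for $x>0$,
$$P(\xi_0\ge x)\le6\sum_{y\ge0}w(y+\lceil x\rceil)\le\frac{12}x.\tag{3.3}$$

### 3.2. Geodesics between two uniform vertices

For vertices $x_1,x_2$ at distance $L$, and $0\le t\le L$, set
$$I_t=\{v:d(x_1,v)=t,\ d(v,x_2)=L-t\},\qquad\operatorname{wd}(x_1,x_2)=\max_t\operatorname{diam}I_t.$$

**Proposition 3.1.** *In $Q_N$, the ratio $\operatorname{wd}(y_1,y_2)/N$ tends to $0$ in probability.*

*Proof.* Fix an integer $h\ge1$. Mark the level $t$ if $I_t$ contains vertices $z,z'$ with $d(z,z')\ge2h+2$, and apply the bijection with delays $-t$ and $t-L$. The map $M$ has two faces, so it is a cycle with trees grafted on it. By Lemma 2.1, $z$ and $z'$ lie on the cycle and have label $0$. By (2.2), every vertex $v$ of the cycle satisfies
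$$2\ell(v)=d(x_1,v)+d(x_2,v)-L\ge0.\tag{3.4}$$

Thus $M$ is obtained by gluing two chains from $z$ to $z'$, whose paths have nonnegative labels. A tree sitting in a corner at $z$ or $z'$ is given to one of the chains, and the other receives a trivial tree. By (2.3), each chain contains a label $\le-h$. Apply the Markov property at the first time a tree reaches $-h$. By (3.2) and (3.3), such chains have total weight at most $4\cdot(12/h)\cdot3$. By (3.1), the expected number of marked levels is $\lesssim N^2/h^2$.

If $\operatorname{diam}I_t\ge4h+2$, moving two vertices of $I_t$ toward $x_1$ shows that the levels $t,t-1,\dots,t-h$ are all marked. Hence $P(\operatorname{wd}(y_1,y_2)\ge4h+2)\lesssim N^2/h^3$. Take $h=\lceil\varepsilon N\rceil$, with $\varepsilon>0$ arbitrary. ∎

## 4. The main estimate

Let $(x_1,x_2,x_3)=(y_1,y_2,\partial)$. With $L$ and $I_t$ as above, set
$$F(t)=\min_{v\in I_t}d(x_3,v),\qquad0\le t\le L.$$
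Each vertex of $I_t$ has a neighbor in each adjacent level, and $Q_N$ is bipartite. So the increments of $F$ are $\pm1$. A *run* is a maximal interval $J$ on which $F$ is monotone, and $|J|$ denotes its length.

**Proposition 4.1.** *There exists $\alpha\in(0,1)$ such that the variables $S_N=\sum_{\text{runs }J}(|J|/N)^\alpha$ are tight.*

The gain over the trivial exponent $\alpha=1$ comes from the following lemma.

**Lemma 4.2.** *Let $\xi_0,\xi_1,\dots$ be independent, identically distributed nonnegative integers with $P(\xi_0\ge x)\le24/x$ for all $x>0$. Put $H(a)=\max_{0\le j<a}(j+\xi_j)$. There exists $\beta\in(0,1)$ such that, for all $k,m\ge1$,*
$$p_k(m):=P\big(\xi_0\vee1\ge k,\ \text{and }H(a)\ge2a-1\text{ for }2\le a\le m\big)\lesssim k^{\beta-1}m^{-\beta}.$$

*Proof.* Set $a_0=1$, $a_1=\xi_0\vee48$ and $a_{i+1}=a_i\vee H(a_i)$. Condition on $(\xi_j)_{j<a_{i-1}}$, which determines $a=a_i$. Since $H(a_{i-1})\le a$, only the fresh variables $\xi_j$ with $a_{i-1}\le j<a$ affect $a_{i+1}$, and $a_{i+1}\le a-1+1\vee\max\xi_j$, the maximum being over these $j$. Conditionally, we therefore have
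$$P(a_{i+1}<2a-1)\ge(1-24/a)^a\ge4^{-24},\qquad P(a_{i+1}>(1+x)a)\le24/x.$$
It follows that
$$E\big[(a_{i+1}/a)^\beta\,\mathbf 1\{a_{i+1}\ge2a-1\}\big]\le1-4^{-24}+\int_0^\infty\beta(1+x)^{\beta-1}\min(1,24/x)\,dx.$$
The integral tends to $0$ with $\beta$. Fix $\beta$ so that the right-hand side is at most $1$. Then
$$a_i^\beta\prod_{1\le l<i}\mathbf 1\{a_{l+1}\ge2a_l-1\},\qquad i\ge1,$$
is a nonnegative supermartingale. On the event in the lemma, it exceeds $m^\beta$ at some time. The maximal inequality, applied given $\xi_0$, yields
$$p_k(m)\le m^{-\beta}E[a_1^\beta;\ \xi_0\vee1\ge k]\lesssim k^{\beta-1}m^{-\beta}.\qquad∎$$

*Proof of Proposition 4.1.* Fix integers $1\le k\le R$. In a quadrangulation of diameter at most $R$, mark the level $t$ if
$$0<t\le L-k,\qquad F(t-1)>F(t)>0,\qquad F(t+k)=F(t)+k.$$
We bound the total weight $W$ of marked objects.

*Step 1: three chains.* Choose $z\in I_t$ with $d(x_3,z)=F(t)$. A neighbor of $z$ that is closer to $x_1$ belongs to $I_{t-1}$. It is therefore farther from $x_2$, and also from $x_3$, because $F(t-1)>F(t)$. The same applies to a neighbor closer to $x_2$. By Lemma 2.1, the delays $\tau_i=-d(x_i,z)$ give a labeled map $M$ in which $z$ has label $0$ and is incident to all three faces.

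Remove the leaves of $M$ repeatedly. In what remains, Euler's formula gives $\sum_v(\deg v-2)=2$, and $z$ has degree $3$ or $4$. If the degree is $3$, no edge at $z$ is a bridge. The graph then consists of three paths $P_{12},P_{13},P_{23}$ from $z$ to a vertex $z'$, where $P_{ij}$ separates $f_i$ from $f_j$. If the degree is $4$, the graph is a figure eight. We regard this as the case where $z'=z$ and one of the paths has length zero.

Thus $M$ is obtained by gluing three chains, in one of two cyclic orders. As before, a tree in a corner at $z$ or $z'$ is given to one of the chains bordering that corner. By (3.4), the labels on $P_{12}$ are nonnegative. Let $l=\ell(z')$, and let $-m_1$ and $-m_2$ be the smallest labels on the paths $P_{13}$ and $P_{23}$. These three integers $l,m_1,m_2$ lie in $[0,R]$.

*Step 2: two constraints.* Suppose that $m=m_1\wedge m_2\ge1$. For $j<m$, let $\xi_j$ be the larger of its values for the chains along $P_{13}$ and $P_{23}$. We show that the event of Lemma 4.2 holds.

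Let $2\le a\le m$, and let $u,u'$ be the first vertices with label $-a$ on $P_{13}$ and $P_{23}$. By (2.2), $d(x_1,u)=t-a$ and $d(x_2,u')=L-t-a$. Since $d(x_1,x_2)=L$, we have $d(u,u')\ge2a$. On the arc of the contour of $f_3$ that goes from $u$ to $u'$ through $z$, all labels are at least $-(H(a)\vee a)$. Hence (2.3) gives
$$2a\le-2a+2(H(a)\vee a)+2,$$
and so $H(a)\ge2a-1$.

Next, let $u$ be the first vertex with label $-1$ on $P_{23}$. Let $-h$ be the smallest label on the arc of the contour of $f_2$ that follows $P_{23}$ between $z$ and $u$. Then $h\le\xi_0\vee1$. The successor paths from the two ends of this arc share a vertex $v$ with label $-h-1$. This vertex lies on a geodesic from $z$ to $x_2$, so $v\in I_{t+h+1}$. Since $u$ is incident to $f_3$,
$$F(t+h+1)\le d(x_3,u)+d(u,v)=F(t)-1+h.$$
But $F$ increases on $[t,t+k]$. Hence $h\ge k$, and $\xi_0\vee1\ge k$.

*Step 3: summation.* Fix $l,m_1,m_2$. By (3.2), the chains along $P_{12}$ have total weight $4\cdot3$. For the other two chains, the constraints concern only the portions before $T_m$. For independent infinite random chains, they hold with probability $p_k(m)$, where $p_k(0)=1$, and Lemma 4.2 applies by (3.3). After $T_{m_i}$, the walk must end at $l$ before hitting $-m_i-1$. By (3.2) and the Markov property, this contributes a factor $3$. Therefore
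$$W\lesssim\sum_{0\le l,m_1,m_2\le R}p_k(m_1\wedge m_2)\lesssim R^2+k^{\beta-1}R^{3-\beta}\lesssim k^{\beta-1}R^{3-\beta}.$$

Take $R=KN$ with $K$ a fixed integer. By (3.1), the expected number of marked levels is $\lesssim(N/k)^{1-\beta}$. On the event $\{\operatorname{diam}Q_N\le KN\}$, every increasing run of length at least $k$ starts at a marked level, unless it starts at $0$ or at the only possible zero of $F$. Decreasing runs are handled by exchanging $x_1$ and $x_2$. So the number $\mathcal N_k$ of runs of length at least $k$ satisfies
$$E[\mathcal N_k;\ \operatorname{diam}Q_N\le KN]\lesssim(N/k)^{1-\beta},\qquad1\le k\le KN.$$

Let $\alpha=1-\beta/2$. Since $|J|^\alpha\le\sum_{k\le|J|}k^{\alpha-1}$, we get
$$E[S_N;\ \operatorname{diam}Q_N\le KN]\lesssim N^{-\alpha}\sum_{k\le KN}k^{\alpha-1}(N/k)^{1-\beta}\lesssim1,$$
with constants depending on $K$. Finally, $\operatorname{diam}Q_N/N$ is tight by Theorem 2.2. ∎

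## 5. Preliminary bounds on distances

Fix $\delta>0$ so small that $\chi:=1-2\delta>\alpha$.

### 5.1. Volumes of balls

Let $B(x,r)$ be the set of vertices of $Q_N$ within distance $r$ of $x$.

**Lemma 5.1.** *The variables $A_N=\max_x\sup_{r\ge1}\#B(x,r)/(r^{4-\delta}N^\delta)$ are tight.*

*Proof.* Fix an integer $r\ge1$. In the random tree with root label $x$, let $V$ be the number of vertices with label in $[1,2r]$, and let $G$ be the event that all labels are positive. Put $\varphi(x)=E_x[e^{\lambda V};G]$. Decomposing at the root gives $\varphi(0)=0$ and
$$\varphi(x)=\frac{e^{\lambda\mathbf 1\{x\le2r\}}}{2-\bar\varphi(x)},\qquad x\ge1.$$
Let $\psi(x)=1-\frac12w(x+r)$. The identity $\bar w-w=w\bar w$ gives
$$\psi(x)\big(2-\bar\psi(x)\big)=1+\tfrac14w(x+r)\,\bar w(x+r).$$
The right-hand side is at least $e^{\lambda\mathbf 1\{x\le2r\}}$ if $\lambda=cr^{-4}$, for a small absolute constant $c>0$. Apply the recursion to trees of height less than $h$, and use induction on $h$. This gives $\varphi\le\psi\le1$, and hence
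$$E_x[e^{\lambda V}-1;G]\le1-P_x(G)=w(x)\le2/x^2.$$

Now take the root label to be $0$, and let $V'$ count the vertices whose label exceeds the minimum by less than $r$. Adding a suitable $jr$, with $j\ge1$, to all labels puts the minimum in $[1,r]$. Then $G$ holds and $V'\le V$. Summing over $j$ gives, for $v>0$,
$$P(V'\ge v)\le\frac{4r^{-2}}{e^{\lambda v}-1}.$$

The law of the tree coding $(Q_N,\partial)$ has density $\lesssim N^{-4}(N^4)^{3/2}=N^2$ with respect to that of the random tree. Also, $\#B(\partial,r)=V'+1\le2V'$. If some ball of radius $r$ contains at least $v$ vertices, then at least $v$ vertices $y$ satisfy $\#B(y,2r)\ge v$. Since $\partial$ is uniform, we obtain, with another constant $c'>0$,
$$P\Big(\max_x\#B(x,r)\ge v\Big)\lesssim\frac{N^4}v\cdot\frac{(N/r)^2}{e^{c'v/r^4}-1}.$$

Take $v=Ar^4(N/r)^\delta$, and sum over the powers of two $r\le N$. The sum tends to $0$ as $A\to\infty$, uniformly in $N$. This suffices, because $Q_N$ has fewer than $2N^4+2$ vertices. ∎

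### 5.2. A Hölder comparison

By the preceding results and Skorokhod's theorem, we may restrict $N$ to a subsequence and assume that the following hold almost surely:

- the convergences in Theorem 2.2 and Proposition 2.3;
- $\operatorname{wd}(y_1,y_2)=o(N)$, and, for each $j$, $\operatorname{wd}(y_j,\partial)=o(N)$ and $y_j\ne\partial$ for large $N$;
- the sequences $S_N$ and $A_N$ are bounded.

The coding functions determine the maps, so these are also defined on the new probability space. We fix an outcome for which the sequence $(U_j)$ is dense and all the almost sure properties above hold. Constants and further subsequences may now depend on this outcome. Write $\kappa=c_4n^{-1/4}$, so that $1/2\le\kappa N\le2$.

**Proposition 5.2.** *We have $D^*(s,t)\lesssim D(s,t)^\chi$ for all $s,t\in[0,1]$.*

*Proof.* For $s\in[0,1]$ and $0<\varepsilon\le2$,
$$\operatorname{Leb}\{u:D(s,u)<\varepsilon\}\lesssim\varepsilon^{4-\delta},\qquad\operatorname{Leb}\{u:D^*(s,u)<\varepsilon\}\gtrsim\varepsilon^{4+\delta}.\tag{5.1}$$
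The first bound follows from the boundedness of $A_N$ and Theorem 2.2(4). The second follows from $D^*\le D^\circ$ and the Hölder continuity of $Z$.

Next, $D^*(i/2n,j/2n)$ tends to $0$ uniformly over the pairs of corners $(i,j)$ of the following kinds: $j$ is the successor of $i$; both have minimal label; or both belong to the same vertex. In the first two cases, $D^\circ$ is uniformly small. In the third, $d_{\mathbf e}$ is uniformly small, and we use compactness and the continuity of $D^*$. Consequently,
$$\max\{D^*(\theta(u),\theta(v)):u,v\text{ adjacent in }Q_N\}\longrightarrow0.$$

Suppose that $D(s,t)<\varepsilon\le1$. Take a geodesic in $Q_N$ from $v_{\lfloor2ns\rfloor}$ to $v_{\lfloor2nt\rfloor}$, and apply $\theta$ to its vertices. For large $N$, this gives a finite sequence of times from $s$ to $t$. Its steps have $D^*$-length less than $\varepsilon$, and its terms are at $D$-distance less than $\varepsilon$ from $s$.

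For every integer $0\le j\le D^*(s,t)/(3\varepsilon)$, some term $u_j$ satisfies $3j\varepsilon\le D^*(s,u_j)<(3j+1)\varepsilon$. The open $D^*$-balls of radius $\varepsilon$ around the $u_j$ are disjoint. They lie in the $D$-ball of radius $2\varepsilon$ around $s$. By (5.1), $D^*(s,t)/\varepsilon\lesssim\varepsilon^{-2\delta}$. Let $\varepsilon\downarrow D(s,t)$. The case $D(s,t)\ge1$ is trivial, since $D^*$ is bounded. ∎

### 5.3. Geodesics toward the distinguished vertex

**Proposition 5.3.** *Suppose that, along a subsequence, the vertex $b=b_N$ lies on a geodesic from $a=a_N$ to $\partial$, and that $\theta(a)\to s$ and $\theta(b)\to t$. Then $D^*(s,t)=D(s,t)$.*

*Proof.* We extract further subsequences whenever needed. We have $D(s,t)=Z_s-Z_t$, and by Proposition 5.2 we may assume that this is positive. Fix $0<\varepsilon<D(s,t)$. Let $\eta$ be a geodesic from $a$ to $\partial$ through $b$, and let $a'$ be its vertex at distance $\lfloor\varepsilon/\kappa\rfloor$ from $a$. Say $\theta(a')\to s'$. Since $D^*(s,s')\lesssim\varepsilon^\chi$ and $\varepsilon$ is arbitrary, it is enough to prove that $D^*(s',t)\le D(s',t)$.

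*Step 1: for some fixed $j$, the path $\eta$ meets the successor path from the corner $i(y_j)$, no later than at $a'$.*

Since $Z_s\ne Z_{s'}$, the segment from $s$ to $s'$ in the CRT is nontrivial, and $Z$ is not monotone along it. It therefore has two interior points such that the label of the second exceeds that of the first by more than $2\rho$, for some $\rho>0$. Let $g'$ and $g$ be the vertices at the same proportions of the path from $a$ to $a'$ in the discrete tree. Rescaled tree distances converge to $d_{\mathbf e}$, so for large $N$ the vertex $g'$ comes before $g$, and
$$\ell(g)-\ell(g')>2\rho/\kappa.$$

Let $\mathcal T(g)$ be the component containing $a$ of the tree with $g$ removed. Its corners form an open arc of the contour, which ends at a corner $i$ of $g$. Every step of $\eta$ goes from a corner to its successor. Let $x$ be the first vertex of $\eta$ outside $\mathcal T(g)$; it is reached no later than $a'$. The step leading to $x$ starts inside the arc, and lands at $i$ or beyond, passing only over corners with labels larger than $\ell(x)$. So $x$ lies on the successor path from $i$.

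The same argument for $g'$ shows that the first vertex of $\eta$ outside $\mathcal T(g')$ has label at most $\ell(g')$. As $\mathcal T(g')\subset\mathcal T(g)$, we get $\ell(x)\le\ell(g')$.

Say $i/2n\to u$, and choose $j$ such that $Z$ oscillates by less than $\rho$ between $u$ and $U_j$. For large $N$, all labels between the corners $i$ and $i(y_j)$ exceed $\ell(g)-2\rho/\kappa>\ell(x)$. The two successor paths have therefore merged by the time they reach $x$.

*Step 2: conclusion.* Follow the successor path from $y_j$ to $x$, and then follow $\eta$. This is a geodesic from $y_j$ to $\partial$ through $a'$ and $b$. Hence $a'$ and $b$ are within distance $\operatorname{wd}(y_j,\partial)=o(N)$ of the vertices with the same labels on the successor path from $i(y_j)$.

Consider the corresponding two corners of this path, using its last corner if $b=\partial$. After rescaling, they converge to times $\tilde s,\tilde t$ such that
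$$D(s',\tilde s)=D(t,\tilde t)=0,\qquad D^\circ(\tilde s,\tilde t)=Z_{s'}-Z_t=D(s',t).$$
By Proposition 5.2, $D^*(s',t)=D^*(\tilde s,\tilde t)\le D(s',t)$. ∎

## 6. Proof of the main result

**Theorem 6.1.** *For the limit of the quadrangulations $Q_N$ constructed above, $D^*(U_1,U_2)=D(U_1,U_2)$ almost surely. Consequently,*
$$D^*(U_1,U_2)\overset{(d)}=Z_{U_1}-\min Z.\tag{6.1}$$

*Proof.* Let $S=\sup_NS_N$ and $\varepsilon\in(0,1)$. Call a run of $F$ *long* if its length is at least $\varepsilon N$. There are at most $S\varepsilon^{-\alpha}$ long runs, and the other runs have total length at most $S\varepsilon^{1-\alpha}N$.

Let $[t,t']$ be a long increasing run. Choose $z\in I_t$ with $d(\partial,z)=F(t)$, and follow a geodesic from $z$ toward $y_2$ until it reaches some $z'\in I_{t'}$. Then
$$d(\partial,z')\ge F(t')=d(\partial,z)+d(z,z'),$$
so $z$ lies on a geodesic from $z'$ to $\partial$. For a decreasing run, make the symmetric choice.

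List these pairs in the order of the runs, starting the list with $y_1$ and ending it with $y_2$. Along a subsequence, the length of the list is constant and the times $\theta$ of its terms converge. We obtain a finite sequence of times from $U_1$ to $U_2$, whose steps are of two kinds.

The steps coming from long runs have equal $D^*$-length and $D$-length, by Proposition 5.3. Their total length is at most $D(U_1,U_2)$.

There are at most $S\varepsilon^{-\alpha}+1$ other steps. A vertex of $I_t$ and a vertex of $I_{t'}$ are within distance $|t-t'|+\operatorname{wd}(y_1,y_2)$ of each other. So the $D$-lengths of these steps add up to at most $2S\varepsilon^{1-\alpha}$. By Proposition 5.2 and the concavity of $x\mapsto x^\chi$, their total $D^*$-length is
$$\lesssim(\varepsilon^{-\alpha})^{1-\chi}(\varepsilon^{1-\alpha})^\chi=\varepsilon^{\chi-\alpha}.$$

Letting $\varepsilon\to0$ gives $D^*(U_1,U_2)\le D(U_1,U_2)$. Both assertions now follow from (2.4). ∎

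Identity (6.1) concerns only the pair $(\mathbf e,Z)$, so it can be applied to any model.

*Proof of Theorem 1.1.* Return to general $q$ and deterministic $n$. Let $D$ be any subsequential limit given by Proposition 2.3. By (2.4) and (6.1), $D(U_1,U_2)\le D^*(U_1,U_2)$, and the two sides have the same law. They are therefore almost surely equal. Fubini's theorem and continuity give $D=D^*$ on $[0,1]^2$. Hence $D_n$ converges in distribution to $D^*$ along the whole sequence.

Put the vertex $v_{\lfloor\sigma t\rfloor}$ in correspondence with the class of $t$ in $\mathbf m_\infty$, and put $\partial$ in correspondence with the class of $\theta(\partial)$. Under Skorokhod's representation, the distortion of this correspondence between $(\mathbf m_n,c_qn^{-1/4}d)$ and $(\mathbf m_\infty,D^*)$ tends to $0$. This is the required Gromov–Hausdorff convergence. ∎

## 7. The case of triangulations

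It remains to indicate how Theorem 2.2 is obtained from the cited results when $q=3$, and to compute $c_3$.

In the tree of [BDG04], white and black generations alternate, and black vertices stand for faces. White vertices of type 1 are the $n/2+1$ vertices of the map other than $\partial$. White vertices of type 2 are the midpoints of the edges whose ends are equidistant from $\partial$. At a corner of a midpoint, we take $v_i$ to be an end of its edge. Heights count white generations.

By [Mi06, Proposition 3], this tree is a critical multitype Galton–Watson tree conditioned on its number of type 1 vertices. With $b=1-1/\sqrt3$, and skipping the black vertices, its law is as follows.

- A type 1 vertex has $Y$ children of type 2, where $P(Y=j)=(1-b)b^j$.
- A type 2 vertex has two children of type 2 with probability $b/2$, and otherwise one child of type 1.
- Giving half-integer labels to midpoints, label increments are independent, uniform on $\{\pm1/2\}$ when the type changes, and zero otherwise.

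If the root edge has equidistant ends, one gets two such trees with roots of type 2. The smaller then has tight size and does not affect the limit.

The increments are centered and the offspring laws have exponential moments. Theorems 2 and 4 of [Mi08] therefore give properties 3 and 4 of Theorem 2.2, with some positive constants. They are stated in depth-first order, and the passage to contour order is standard [LG05, Section 1.6].

To identify $c_3$, we look at the genealogy of type 1 vertices alone, as suggested in [LG13, Section 8.2]. Let $Y'$ be the number of type 1 descendants of a type 2 vertex that have no type 1 ancestor in its subtree. Decomposing at the first generation gives
$$E[Y']=\frac{1-b/2}{1-b}=\frac1{E[Y]},\qquad E[Y'(Y'-1)]=\frac b{1-b}\,E[Y']^2=E[Y]\,E[Y']^2.$$
Since $E[Y(Y-1)]=2E[Y]^2$, the offspring law of this genealogy has mean $1$ and variance
$$E[Y(Y-1)]\,E[Y']^2+E[Y]\,E[Y'(Y'-1)]=3.$$

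By Aldous's theorem [Al93], the generation of a uniform type 1 vertex is asymptotically distributed as $(2/\sqrt3)\sqrt{n/2}\;\mathbf e_{U_1}$. Each generation adds an independent centered increment of variance $1/2$ to its label. The label is thus asymptotically distributed as $(n/6)^{1/4}Z_{U_1}$, and $c_3=6^{1/4}$.
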